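\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\sing{\operatorname{sing}}
\def\crit{\operatorname{crit}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\CC{\widehat{\mathbb C}}
\def\S{\mathcal{S}}
\def\B{\mathcal{B}}
\def\eps{\varepsilon}
\def\dbar{\overline{\partial}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\begin{document}
\title{The Hausdorff dimension of Julia sets of functions with two finite singular values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We prove that if $1\leq s\leq d\leq 2$ and $d>1$, then some entire function with only two
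finite singular values has an escaping set of Hausdorff dimension $s$ and a Julia set of
Hausdorff dimension~$d$. We also prove that the Hausdorff dimension of the Julia set of
$\lambda\tan z$ takes every value in $(1/2,2]$.
\end{abstract}

\section{Introduction and main results}
Let $f\colon\C\to\CC$ be a transcendental meromorphic function. Its Julia set $J(f)$ is the
complement of the largest open set on which all iterates $f^n$ exist and form a normal family.
Its escaping set $I(f)$ consists of the points whose orbits are defined and tend to~$\infty$.
Background material can be found in~\cite{Bergweiler1993,BergweilerRempe}.

The critical and asymptotic values of $f$ in $\CC$ are called singular values, and
$\sing(f^{-1})$ is the set formed by them. Following~\cite{BC}, we write $f\in\S_q$ if this set
has exactly $q$ elements. The union of the classes $\S_q$, $q\geq 2$, is the Speiser class~$\S$.
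It is contained in the Eremenko--Lyubich class $\B$, where the finite singular values are only
required to be bounded. For entire functions $\infty$ is always a singular value. So the entire
functions in $\S_3$ have two finite singular values, while those in $\S_2$ have the form
$ae^{bz}+c$.

We ask which values the Hausdorff dimension $\dim J(f)$ takes in these classes. It is always
positive~\cite{Stallard1994}, and Bergweiler and Cui~\cite{BC} proved that every number in
$(0,2]$ occurs for some $f\in\S_3$. As reported in~\cite[Section~1]{FuSu}, they later showed
that $\dim I(f)$ can be prescribed at the same time. Their functions have poles, and two cases
were left open: entire functions, and the class~$\S_2$.

For entire $f\in\B$ we have
\begin{equation}\label{nec}
1\leq\dim I(f)\leq\dim J(f)\leq 2\quad\text{and}\quad\dim J(f)>1;
\end{equation}
see \cite[Theorem~9.1]{BergweilerRempe}, \cite[Theorem~1]{EL} and~\cite{Stallard1996}.
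Stallard~\cite{Stallard2000} realized every value of $\dim J(f)$ in $(1,2)$ by entire functions
in~$\B$, and Rempe and Stallard~\cite{RS} did the same for $\dim I(f)$ and the interval $[1,2]$.
The Speiser class is more rigid. Albrecht and Bishop~\cite{AB} found entire functions in $\S_4$
with $\dim J(f)$ arbitrarily close to~$1$, and they stated as an open problem whether every
dimension between $1$ and $2$ occurs for an entire function in~$\S$. Very recently, Fu and
Su~\cite{FuSu} solved the corresponding problem for escaping sets, using entire functions whose
finite singular values lie in $\{-1,0,1\}$.

We solve the problem of Albrecht and Bishop. In fact, we show that \eqref{nec} is the only
restriction on the two dimensions, even in~$\S_3$.

\begin{theorem}\label{thm1}
Let $1\leq s\leq d\leq 2$ with $d>1$. Then there is an entire function $f\in\S_3$ with
$\dim I(f)=s$ and $\dim J(f)=d$.
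\end{theorem}

The number of singular values cannot be reduced, since both dimensions equal $2$ for
exponential maps~\cite{McMullen1987}.

For meromorphic $f\in\S_2$ we have $\dim J(f)>1/2$; see~\cite{Baranski,Mayer}.
Bara\'nski~\cite[Section~4]{Baranski} proved that $\dim J(\lambda\tan z)$ runs through
$(1/2,1]$ as $\lambda$ runs through $(0,1]$. Bergweiler and Cui~\cite[Section~1]{BC} expected
that the values in $(1,2]$ also occur in~$\S_2$. We confirm this.

\begin{theorem}\label{thm2}
Let $1/2<d\leq 2$. Then $\dim J(\lambda\tan z)=d$ for some $\lambda\in\C\setminus\{0\}$.
\end{theorem}

Together with~\cite{BC}, these theorems determine the possible values of $\dim J(f)$ for every
bound on the number of singular values:
\[
\begin{array}{l|cc}
 &\text{meromorphic}&\text{entire}\\ \hline
\text{two singular values}&(1/2,2]&\{2\}\\
\text{at most $q$ singular values, $q\geq 3$}&(0,2]&(1,2]
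\end{array}
\]

As in~\cite{BC}, the exact value $d$ is reached by the intermediate value theorem within a
family of hyperbolic maps. Large dimensions are supplied by the next result, in which nothing
is assumed about the singular values.

\begin{theorem}\label{thm3}
Let $f$ be a transcendental meromorphic function with $f(0)=0$ and $f'(0)=1$ which has at least
five simple zeros. Then
\[
\sup_{0<|\lambda|<1}\dim J(\lambda f)=2.
\]
\end{theorem}

It follows, by a translation, that $\sup_{a\neq 0,\,b}\dim J(af+b)=2$ for every transcendental
meromorphic function~$f$. The mechanism behind Theorem~\ref{thm3} is parabolic implosion.
Shishikura~\cite{Shishikura} used it to obtain rational Julia sets of large dimension, and the
idea of gaining the dimension $2p/(p+1)$ from $p$ petals is due to
McMullen~\cite{McMullen2000}. We give a direct proof, using the familiar comparison of a
near-parabolic germ with a flow; cf.~\cite{BuffTan}.

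The examples in \cite{AB,FuSu} are obtained by quasiconformal folding. Ours have the form
$\exp(-2\pi i\cos e^{H})$, up to affine maps. Such a function is in $\S_3$ once the finite
singular values of $H$ lie in the set $\{\zeta\colon\cos e^\zeta\in\Z\}$. This set is
exponentially dense in the right half-plane, so that $H$ can be taken to be a very small
perturbation of an explicit function.

\section{Preliminary results}
We write $D(a,r)$ for the open disk with center $a$ and radius $r$, and $\D=D(0,1)$. The notation
$A\lesssim B$ means $A=O(B)$, and $A\asymp B$ means $A\lesssim B\lesssim A$. Arguments are taken
in $(-\pi,\pi]$. Throughout, $f_\lambda:=\lambda f$.

The first lemma combines two standard arguments.

\begin{lemma}\label{cont}
Let $f\in\S$ with $f(0)=0$ and $f'(0)=1$. Suppose that the finite singular values of $f$ are $0$
and $v$, or that $f$ is odd and they are $\pm v$. Then $\dim J(f_\lambda)$ depends continuously
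on $\lambda$ for $0<|\lambda|<1$.
\end{lemma}
\begin{proof}
We first show that the basin $A$ of $0$ contains all finite singular values of~$f_\lambda$.
Otherwise $A\setminus\{0\}$ contains none of them. Let $\psi(\zeta)=\zeta+\dots$ be the local
solution of $\psi(\lambda\zeta)=f_\lambda(\psi(\zeta))$, and suppose that $\psi$ is univalent in
$D(0,r)$, with image $W\subset A$. Since $f_\lambda$ is a covering over $W\setminus\{0\}$ and
$f_\lambda'(0)\neq 0$, the component of $f_\lambda^{-1}(W)$ containing $0$ is mapped
biholomorphically onto~$W$. Hence $\psi$ extends univalently to $D(0,r/|\lambda|)$. Repeating
this gives a univalent map $\C\to A$, which is impossible.

Now fix $\lambda_0$ and a repelling cycle of $f_{\lambda_0}$. The cycle persists for $\lambda$
in a disk $\Lambda$ around~$\lambda_0$. As $J(f_\lambda)$ contains no finite singular value, the
backward orbit of the cycle is dense in $J(f_\lambda)$. By successively lifting under $f$, each
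of its points can be continued holomorphically over~$\Lambda$, and by uniqueness of lifts
different points do not collide. The extension theorem for holomorphic
motions~\cite[Chapter~12]{AIM} shows that $J(f_\lambda)$ is the image of $J(f_{\lambda_0})$
under a $K(\lambda)$-quasiconformal map, where $K(\lambda)\to 1$ as $\lambda\to\lambda_0$. This
map and its inverse are locally H\"older continuous with exponent $1/K(\lambda)$.
\end{proof}

For $1\leq s<2$ and $\re x>0$ we put
\begin{equation}\label{theta}
\theta(x):=\begin{cases}x^{-\gamma}\ \text{ with }\gamma:=\dfrac{2-s}{s-1}&\text{if }s>1,\\
\exp(-\sqrt{x})&\text{if }s=1,\end{cases}
\end{equation}
and we abbreviate $\theta_z:=\theta(\log|z|)$. Thus $\theta_z\to0$ and $\theta_z=|z|^{-o(1)}$
as $z\to\infty$. Tracts of angular width $(\log|z|)^{-\gamma}$, and covering arguments like the
following one, go back to Stallard~\cite{Stallard2000}; see also~\cite{AB,FuSu,RS}.

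\begin{lemma}\label{upper}
Let $G$ be a transcendental entire function whose finite singular values are integers.
Suppose that
\begin{equation}\label{thin}
|\arg z|\lesssim\theta_z\quad\text{for large $z$ with }\im G(z)\geq 1
\end{equation}
and
\begin{equation}\label{length}
\int_{\{\im G=1\}}\frac{|G'(z)|^{1-t}}{(1+|z|)^t}\,|dz|<\infty\quad\text{for }1<t<2.
\end{equation}
Suppose also that $G(0)\in\Z$, and put $f:=\exp(-2\pi iG)-1$. If $s\leq d<2$ and $d>1$, then
$\dim J(f_\lambda)\leq d$ for all sufficiently small $\lambda\neq 0$.
\end{lemma}
\begin{proof}
The branches $\varphi_j$ of $G^{-1}$ in the upper half-plane are univalent and omit~$0$. By
Koebe's one quarter theorem,
\begin{equation}\label{koebe}
|\varphi_j'(\omega)/\varphi_j(\omega)|\leq 4/\im\omega .
\end{equation}
Let $1<t<2$ and $U_t:=\sum_j|\varphi_j'/\varphi_j|^t$. Each term is bounded and subharmonic for
$\im\omega\geq 1$. So $U_t$ is majorized there by the Poisson integral of its values on the line
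$\im\omega=1$, and these values are integrable by~\eqref{length}. The sum of the integer
translates of the Poisson kernel is bounded for $\im\omega\geq 2$. Hence
$\sum_{k\in\Z}U_t(\omega+k)$ is bounded for $\im\omega\geq 2$. We apply this with an exponent
$t'\in(1,t)$ and use~\eqref{koebe} again. Writing $w+1=e^{-2\pi i\omega}$, we obtain for large
$w$ that
\begin{equation}\label{L}
L_t(w):=\sum_{f(z)=w}\left|\frac{w}{zf'(z)}\right|^t
\lesssim\sum_{k\in\Z}U_t(\omega+k)\lesssim(\log|w|)^{t'-t}.
\end{equation}
The corresponding sum for $f_\lambda$ is $L_t(w/\lambda)$.

Let $|\lambda|<e^{-5\pi}$ be so small that $|f_\lambda(z)|<1$ for $|z|\leq 3$ and
$L_d(w/\lambda)\leq 1/2$ for $|w|\geq 1$. Let $d<t<2$. Then also $L_t(w/\lambda)\leq 1/2$ for
$|w|\geq 1$. The set $\{|w|>1\}$ contains its preimage under $f_\lambda$, but not the singular
values $0$ and~$-\lambda$. Points $z\in J(f_\lambda)\cap\C$ satisfy $|z|\geq 3$ and
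$\im G(z)\geq 1$. By~\eqref{thin} they can be covered by disks $D(w_j,r_j)$ with $|w_j|\geq 3$
and $r_j\leq|w_j|/4$ such that, for each $k\in\N$, there are $O(1/\theta(k))$ disks with
$k\leq\log|w_j|<k+1$, and these satisfy $r_j/|w_j|\lesssim\theta(k)$.

All branches $\varphi$ of $f_\lambda^{-n}$ are univalent in $D(w_j,|w_j|/2)$ and omit~$0$. The
sets $\varphi(D(w_j,r_j))$ cover $J(f_\lambda)\cap\C$. By Koebe's theorems, their diameters in
the metric $|dz|/|z|$ are $O(r_j|\varphi'(w_j)/\varphi(w_j)|)$. By the chain rule
and~\eqref{L}, the sum of the $t$-th powers of these diameters is at most a constant times
\[
2^{-n}\sum_j\left(\frac{r_j}{|w_j|}\right)^tL_t(w_j/\lambda)
\lesssim 2^{-n}\sum_{k=1}^\infty\theta(k)^{t-1}k^{t'-t}.
\]
The last series converges if $t'$ is close to~$1$. This is clear for $s=1$, while for $s>1$ we
have $(\gamma+1)(t-1)=(t-1)/(s-1)>1$. Letting $n\to\infty$ gives $\dim J(f_\lambda)\leq t$, and
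we may let $t\to d$.
\end{proof}

We need two lower bounds for the dimension of Cantor sets. The first one is a special case
of~\cite[Proposition~9.7]{Falconer}, and the second one is a form of the mass distribution
principle.

\begin{lemma}\label{ifs}
Let $S_1,\dots,S_N$ be contractions of a closed disk into itself with pairwise disjoint images.
If $|S_k(x)-S_k(y)|\geq b|x-y|$ for some $b>0$ and all $k,x,y$, then the limit set has dimension
at least $\log N/\log(1/b)$.
\end{lemma}

\begin{lemma}\label{tree}
Let $s>0$ and $L\geq 1$. Consider a rooted tree in which each vertex $v$ has $N_v\in\N$ children
and carries a number $\rho_v\in(0,1/2]$, with $\rho_v\to 0$ as the depth of $v$ tends
to~$\infty$. For each child $v'$ of $v$, let $\beta_{v'}\colon\overline\D\to\overline\D$ satisfy
\[
L^{-1}\rho_v|x-y|\leq|\beta_{v'}(x)-\beta_{v'}(y)|\leq L\rho_v|x-y|.
\]
Suppose that, for $\rho_v\leq r\leq 1$, a set of diameter at most $r$ meets
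$\beta_{v'}(\overline\D)$ for at most $LN_vr^s$ children~$v'$ of~$v$. Then the set of points
$\bigcap_n(\beta_{v_1}\circ\dots\circ\beta_{v_n})(\overline\D)$, taken over all infinite
branches $(v_n)$ of the tree, has dimension at least~$s$.
\end{lemma}
\begin{proof}
Let $0<t<s$. Passing to a subtree, we may assume that $L^{1+t}\rho_v^{s-t}\leq 1$ for all~$v$.
Starting at $v$ and choosing children uniformly at random, we obtain a probability measure
$\mu_v$ on the limit set of the subtree with root~$v$. It suffices to show that
$\mu_v(E)\leq Lr^t$ for all $v$ whenever $\diam E\leq r$. This is clear if $r\geq\rho_v$, and in
particular if $r\geq 1/2$. Suppose that it holds for $r\geq 2^{-k}$, and let
$2^{-k-1}\leq r<\rho_v$. Then $E$ meets at most $LN_v\rho_v^s$ of the sets
$\beta_{v'}(\overline\D)$, and $\diam\beta_{v'}^{-1}(E)\leq Lr/\rho_v$. As
$Lr/\rho_v\geq 2^{-k}$, we find that $\mu_v(E)\leq L\rho_v^s\cdot L(Lr/\rho_v)^t\leq Lr^t$.
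\end{proof}

The next result is a well-known consequence of the Ahlfors five islands theorem;
see~\cite{Bergweiler2000}.

\begin{lemma}\label{islands}
Let $f$ be transcendental and meromorphic and let five Jordan domains with pairwise disjoint
closures be given. Then every domain meeting $J(f)$ has a subdomain which some iterate of $f$
maps biholomorphically onto one of them.
\end{lemma}

Finally we record a standard fact about the Beltrami equation.

\begin{lemma}\label{beltrami}
If the norm of $\mu$ in the Sobolev space $W^{2,2}(\C)$ is small enough, then
$\dbar\phi=\mu\,\partial\phi$ has a $C^1$-solution $\phi$ such that $\phi(z)-z$ has Lipschitz
constant at most $1/2$ and $\phi(z)=z+O(|z|^{1/2})$ as $z\to\infty$. In particular, $\phi$ is a
bi-Lipschitz homeomorphism of~$\C$.
\end{lemma}
\begin{proof}
The space $W^{2,2}(\C)$ is a Banach algebra of bounded continuous functions on which the Beurling
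transform $S$ is bounded. So the Neumann series gives a solution of $\sigma=\mu+\mu S\sigma$ of
small norm. Both $\sigma$ and $S\sigma$ are continuous, uniformly small and in~$L^4$. Take $\phi$
with $\dbar\phi=\sigma$ and $\partial\phi=1+S\sigma$; see~\cite[Chapter~4]{AIM}. The estimate at
$\infty$ follows from Morrey's inequality.
\end{proof}

\section{Proof of Theorems~\ref{thm2} and~\ref{thm3}}
\begin{proof}[Proof of Theorem~\ref{thm3}]
Fix an integer $q\geq 2$ and put $\lambda_0:=e^{2\pi i/q}$. Near $\lambda_0$ we use
$\eps:=\lambda^{-q}-1$ as parameter, and we denote by $g=g_\eps$ the local inverse of
$f_\lambda^q$ that fixes~$0$. Since $f$ is transcendental, $g_0$ is not the identity. After a
linear conjugation we thus have $g_0(z)=z-z^{p+1}/p+\dots$, where $p$ is a multiple of~$q$;
see~\cite[Section~10]{Milnor}. Hence
\begin{equation}\label{X}
X(z):=g(z)-z=\eps z(1+O(z))-\frac1pz^{p+1}(1+O(z)).
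\end{equation}
For each large $n$ we will find a parameter with $|\eps|=1/n$ such that $|\lambda|<1$ and
\begin{equation}\label{goal}
\dim J(f_\lambda)\geq\frac{2p}{p+1}-o(1)\quad\text{as }n\to\infty.
\end{equation}
This suffices, since $q$ is arbitrary. All constants below are independent of~$n$.

\medskip\noindent\emph{Step 1: the petals.}
Put $w(z):=z^{-p}$. By~\eqref{X} we have $w(g(z))-w(z)=1+O(|z|)+O(|\eps w(z)|)$. We fix small
$r_0,c>0$ and put $U:=D(0,r_0)$ and $W:=r_0^{-p}$. Then $|X'|\leq 1/2$ in $D(0,3r_0)$, so that
$g$ is injective there, and
\begin{equation}\label{drift}
|w(g(z))-w(z)-1|\leq\tfrac12\quad\text{if }z\in U\text{ and }|w(z)|\leq cn.
\end{equation}
Let $P_1,\dots,P_p$ be the components of $\{\re w>2W\}$. Each $P_j$ meets two different
parabolic basins of $f_{\lambda_0}^q$ and hence meets $J(f_{\lambda_0})$. We apply
Lemma~\ref{islands} to small disks around five simple zeros of~$f$. It gives a point of $P_j$
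which is a simple zero of some iterate $f_{\lambda_0}^{m_j}$. So there are $\varrho>0$ and
compact sets $B_j\subset P_j$ with $\diam w(B_j)<1/2$ such that, for all $\lambda$ near
$\lambda_0$, there is a univalent branch
\[
\beta_j\colon D(0,2\varrho)\to B_j
\]
of $f_\lambda^{-m_j}$ with $|\beta_j'(0)|\asymp 1$.

\medskip\noindent\emph{Step 2: an almost invariant form.}
Put
\[
V:=\frac{X}{1+X'/2},\quad\omega:=\frac{dz}{V(z)}\quad\text{and}\quad m(z):=\frac1n+|z|^p.
\]
By~\eqref{X}, the functions $X/z$, $X'$ and $zX''$ are $O(m)$. For $z\in U$ and $0\leq x\leq 1$,
Taylor's formula gives
\[
X(z+xX)=X\cdot(1+xX'+O(m^2))\quad\text{and}\quad X'(z+xX)=X'+O(m^2),
\]
where $X$, $X'$ and $m$ are evaluated at~$z$. If $X(z)\neq 0$, it follows that the segment from
$z$ to $g(z)$ has bounded length with respect to $|\omega|$ and that, integrating along this
segment,
\begin{equation}\label{inv}
\int_z^{g(z)}\omega=1+O(m(z)^2)\quad\text{and}\quad g^*\omega=(1+O(m(z)^2))\,\omega .
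\end{equation}
The errors accumulate slowly: if $z_0,\dots,z_{l-1}\in U$ and $z_{k+1}=g(z_k)$, then
\begin{equation}\label{sum}
\sum_{k=0}^{l-1}m(z_k)^2\lesssim 1+\frac ln.
\end{equation}
It is enough to check this for $l\leq cn/4$. The terms with $|w(z_k)|\geq cn/2$ are $O(n^{-2})$.
From the first index with $|w(z_k)|<cn/2$ onwards, \eqref{drift} applies at every step, so that
$\re w(z_k)$ increases by at least $1/2$ each time. As $|w(z_k)|\geq W$, the sum of
$|w(z_k)|^{-2}$ over these indices is bounded.

\medskip\noindent\emph{Step 3: the choice of the parameter.}
The zeros of $X$ in $D(0,3r_0)$ are $\sigma_0=0$ and $p$ further points
$\sigma_1,\dots,\sigma_p$, which satisfy $\sigma_j^p\sim p\eps$ and $X'(\sigma_j)\sim-p\eps$.
The residue of $\omega$ at $\sigma_j$ is $a_j=1/X'(\sigma_j)+1/2$. The function
$\max_{j\geq 1}\re a_j$ is continuous on the circle $|\eps|=1/n$ and asymptotic to $\mp n/p$ at
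$\eps=\pm1/n$. We choose $\eps$ on this circle such that
\[
\max_{j\geq 1}\re a_j=-\log n.
\]
Integration over $\partial U$ shows that $\sum_{j\geq 0}a_j$ is bounded. Hence $\re a_0>0$ for
large~$n$. Since $\re a_0=(|1+\eps|^2-1)/(2|\eps|^2)$, this means that $|\lambda|<1$.

Let $\sigma$ be a point $\sigma_j$ at which the maximum is attained and let $a$ be the residue
there. Thus $\re a=-\log n$, $|a|\sim n/p$ and $|\sigma|\asymp n^{-1/p}$.

\medskip\noindent\emph{Step 4: a region attracted to $\sigma$.}
The function $\exp(a^{-1}\int\omega)$ is a local coordinate at~$\sigma$. Its inverse $\psi$
satisfies $\psi(0)=\sigma$ and $\zeta\psi'(\zeta)=aV(\psi(\zeta))$. Let $D(0,R)$ be the largest
disk to which $\psi$ extends holomorphically with values in~$U$. Then $R<\infty$ by Liouville's
theorem. The differential equation shows that $\psi$ extends across the boundary circle. So
$\psi(\zeta^*)\in\partial U$ for some $\zeta^*$ with $|\zeta^*|=R$. Put
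\[
y(u):=-|a|\re(u/a)\quad\text{and}\quad\Psi(u):=\psi(\zeta^*e^{u/a}).
\]
Then $\Psi$ maps the half-plane $\{y>0\}$ into $U$, and $y(u)$ is the distance of $u$ from the
boundary of this half-plane. We have $\Psi(0)\in\partial U$, $\Psi'=V\circ\Psi$, and
$\Psi(u)\to\sigma$ as $y(u)\to\infty$. By uniqueness for this differential equation, $\Psi$ omits
the zeros of $V$, and a path $\Gamma$ which starts at $\Psi(u)$ and satisfies
$\int_\Gamma|\omega|<y(u)$ ends at $\Psi(u+\int_\Gamma\omega)$. We call this the lifting
property.

We claim that there is a constant $Y$ such that if $y(u_0)\geq 2Y$, then
\begin{equation}\label{up}
g^k(\Psi(u_0))=\Psi(u_k)\quad\text{with}\quad y(u_k)\geq y(u_0)-Y+\frac{k\log n}{n}
\end{equation}
for all $k\geq 0$. Indeed, as long as $y(u_k)\geq Y$, the lifting property and~\eqref{inv} allow
us to take $u_{k+1}=u_k+1+O(m(\Psi(u_k))^2)$. By~\eqref{sum} we then have
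$y(u_{k+1})\geq y(u_0)+(k+1)y(1)-C(1+(k+1)/n)$ with a constant~$C$. Since
$y(1)=(\log n)/|a|\sim p(\log n)/n$ and $p\geq 2$, the claim follows by induction if $Y$ and $n$
are large.

\medskip\noindent\emph{Step 5: one of the sets $B_j$ enters this region.}
Let $z^*:=\Psi(u_0)$, where $|u_0|=y(u_0)=2Y$. This point is joined to $\partial U$ by a path of
$|\omega|$-length~$2Y$. As $|V(z)|\lesssim|z|$, we have $|w(z^*)|\lesssim 1$. The orbit of $z^*$
stays in $U$ by~\eqref{up}. So by~\eqref{drift} it contains a point $z'$ with $\re w(z')\geq 3W$
and $|w(z')|\lesssim 1$. Let $j$ be such that $z'\in P_j$. There is a closed rectangle in
$\{\re w>2W\}$, independent of $n$, whose preimage $K$ in $P_j$ contains $z'$, $B_j$ and
$g_0(B_j)$ in its interior.

Put $l:=\lceil n/\sqrt{\log n}\,\rceil$. Since $l=o(n)$, the estimate~\eqref{drift} applies to
the first $l$ steps of every orbit starting in $K$, and $g^k(K)\subset P_j$ for $k\leq l$.
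By~\eqref{inv} and~\eqref{sum} we have $|(g^l)^*\omega|\lesssim|\omega|$ on~$K$. So every point
of $g^l(K)$ is joined to $g^l(z')$ by a path of bounded $|\omega|$-length. By~\eqref{up},
$g^l(z')=\Psi(u)$ with $y(u)\geq\sqrt{\log n}$. The lifting property and~\eqref{up} now yield
\[
g^k(K)\subset\Psi\!\left(\left\{y\geq\tfrac12\sqrt{\log n}\right\}\right)\quad\text{for }k\geq l.
\]
They also show that all orbits starting in $K$ stay in $U$ and tend to~$\sigma$. In particular,
all iterates $g^k$ are injective on~$K$. Cauchy's estimate gives
$|V(\Psi(u))|=|\Psi'(u)|\leq r_0/y(u)$. As $n\to\infty$, the function $V$ tends uniformly on
$\overline U$ to a function whose only zero is~$0$. Hence
\begin{equation}\label{small}
\sup\{|g^k(z)|\colon z\in K,\ k\geq l\}\to 0\quad\text{as }n\to\infty.
\end{equation}
We have $g^k(B_j)\cap B_j=\emptyset$ for $1\leq k\leq l$ by~\eqref{drift}, and for $k\geq l$
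by~\eqref{small}. As $g$ is injective, the sets $g^k(B_j)$, $k\geq 0$, are pairwise disjoint.

\medskip\noindent\emph{Step 6: the convergence to $\sigma$ is slow.}
By~\eqref{X} we have $aV(\sigma x)/\sigma\to x(x^p-1)/p$, locally uniformly in~$x$. So for a
small constant $\kappa>0$ we have
\[
\frac\omega a=\left(\frac1{z-\sigma}+O\!\left(\frac1{|\sigma|}\right)\right)dz,\quad
|X(z)|\asymp\frac{|z-\sigma|}{n}\quad\text{and}\quad |w(z)|\asymp n
\]
in $\Delta:=D(\sigma,\kappa|\sigma|)$. Put $z_k:=g^k(\beta_j(0))$ and let $k_1$ be minimal such
that $z_k\in\Delta$ for all $k\geq k_1$. Then $k_1>l$, since $w(z_l)=o(n)$. Moreover,
$|z_{k_1}-\sigma|\geq|z_{k_1-1}-\sigma|/2\geq\kappa|\sigma|/2$. For
\begin{equation}\label{range}
k_1\leq k\leq k_1+\frac{n^2}{\log n}
\end{equation}
we integrate $\omega/a$ along the polygon $z_{k_1},\dots,z_k$ and take real parts.
By~\eqref{inv} this gives
\[
\log\left|\frac{z_k-\sigma}{z_{k_1}-\sigma}\right|
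=(k-k_1)\left(-\frac{\log n}{|a|^2}+O(n^{-3})\right)+O(1)=O(1).
\]
Thus $|g^k(z_1)-g^k(z_0)|=|X(z_k)|\asymp n^{-1-1/p}$. The points $z_0$ and $z_1$ lie in a fixed
compact subset of the interior of~$K$. So $|(g^k)'(z_0)|\gtrsim n^{-1-1/p}$ by Koebe's
distortion theorem.

For $k$ satisfying~\eqref{range}, the maps $S_k:=g^k\circ\beta_j$ are univalent in
$D(0,2\varrho)$ and have pairwise disjoint images. By~\eqref{small} they are contractions of
$\overline{D(0,\varrho)}$ into itself, and by Koebe's theorem they satisfy
$|S_k(x)-S_k(x')|\gtrsim n^{-1-1/p}|x-x'|$ there. They are inverse branches of iterates
of~$f_\lambda$. So repelling periodic points are dense in their limit set, which therefore lies
in $J(f_\lambda)$. Lemma~\ref{ifs} gives
\[
\dim J(f_\lambda)\geq\frac{2\log n-\log\log n}{(1+1/p)\log n+O(1)},
\]
which is~\eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
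By Lemma~\ref{cont}, the values of $\dim J(\lambda\tan z)$ for $0<|\lambda|<1$ form an interval.
Its infimum is $1/2$ by Bara\'nski's result, and its supremum is $2$ by Theorem~\ref{thm3}.

For $d=2$ we take $\lambda=\pi i$. Then both singular values are mapped to the repelling fixed
point~$0$. Functions in $\S$ have neither wandering domains nor Baker domains, and every other
type of Fatou component requires a singular orbit which does not end in a repelling cycle;
see~\cite[Section~4]{Bergweiler1993}. So the Julia set is~$\CC$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}
For $s=d=2$ we can take $f(z)=\sin z$; see~\cite{McMullen1987}. So let $1\leq s<2$ and let
$\theta$ be given by~\eqref{theta}. We construct an entire function $h$, perturb it to an entire
function $H$, and then study $G=\cos e^H$.

For $|z|>1$ with $z\notin(1,\infty)$ we put, using principal branches,
\[
h_0(z):=-\sqrt{-z}\,\exp\!\left(\int_1^{\log(-z)}\theta(x)\,dx\right).
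\]
On $(1,\infty)$ we use the boundary values from above. We have $\theta(x+iy)\sim\theta(x)$ as
$x\to\infty$, uniformly for $|y|\leq\pi$. Hence, as $z\to\infty$,
\begin{equation}\label{h0}
|h_0(z)|=|z|^{1/2+o(1)},\qquad h_0'(z)\sim\frac{h_0(z)}{2z}
\end{equation}
and
\begin{equation}\label{reh0}
\re h_0(z)=|h_0(z)|\sin\!\left((1+o(1))(\pi-|\arg z|)\theta_z-\tfrac12|\arg z|\right).
\end{equation}
Also, $|h_0'(z)|\asymp|h_0'(z')|$ for large $|z|\asymp|z'|$.

We remove the discontinuity of $h_0$ by adding a function which is very large near the positive
axis. Put
\[
\tau(z):=\exp(z^{1/4}),\quad\eta(z):=|\im z^{1/4}|\quad\text{and}\quad
\Omega:=\{z\colon\eta(z)\leq 2\pi/3\}.
\]
Then $\re\tau=|\tau|\cos\eta$. For large $z$ with $\eta(z)\leq\pi$ we have
$|\tau(z)|\sim\exp(|z|^{1/4})$ and $|\arg z|\lesssim|z|^{-1/4}=o(\theta_z)$.

\begin{lemma}\label{model}
There is an entire function $h$ such that, as $z\to\infty$,
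\begin{align}
h&=h_0+O(1)&&\text{for }\eta\geq\pi/2,\label{ha}\\
h'&=(1+o(1))h_0'&&\text{for }\eta\geq5\pi/8,\label{hb}\\
h'&=(1+o(1))h_0'+(1+o(1))\tau'e^\tau&&\text{for }\eta\leq3\pi/4.\label{hc}
\end{align}
\end{lemma}
\begin{proof}
Let $\mathcal C$ denote convolution with $1/(\pi z)$. For a Schwartz function $g$ we have
$\dbar\mathcal Cg=g$, and $\mathcal Cg$ and its derivatives are $O(1/|z|)$.

We use smooth cut-off functions $\chi_j(z)=b_0(|z|)b_j(\eta(z))$, $j=1,2$, with values in
$[0,1]$. Here $b_0=0$ on $[0,r_1]$ and $b_0=1$ on $[2r_1,\infty)$, with $r_1$ large;
$b_1=0$ on $[0,\pi/8]$ and $b_1=1$ on $[\pi/4,\infty)$; and $b_2=1$ on $[0,3\pi/4]$ and $b_2=0$
on $[\pi,\infty)$. Then $\chi_1h_0$ and $\chi_2e^\tau$ are smooth in~$\C$, and
$e^\tau\dbar\chi_2$ is a Schwartz function. So
$E:=\chi_2e^\tau-\mathcal C(e^\tau\dbar\chi_2)$ is entire.

Write $\dbar(\chi_1h_0)=g_1+g_2$ with smooth functions, where $g_1$ has compact support and
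$g_2$ is supported where $\eta\leq\pi/4$ and $|E|\geq|e^\tau|/2$. Then $g_2/E$ is a Schwartz
function and
\[
h:=\chi_1h_0-\mathcal Cg_1+E\cdot(1-\mathcal C(g_2/E))
\]
is entire. We have $h=\chi_1h_0+\chi_2e^\tau(1+v_1)+v_2$, where $v_1$, $v_2$ and their first
derivatives are $O(1/|z|)$. The assertions follow, because $1/|z|=o(|h_0'|)$ and because
$\re\tau\geq|\tau|/2$ for $\eta\leq\pi/4$, while $\re\tau\leq-|\tau|/3$ for
$5\pi/8\leq\eta\leq\pi$.
\end{proof}

By \eqref{h0}, \eqref{reh0} and~\eqref{ha} we have, for large $z$,
\begin{align}
\re h(z)&\geq|z|^{1/3}&&\text{if }|\arg z|\leq3\theta_z\text{ and }\eta(z)\geq\pi/2,\label{pos}\\
\re h(z)&\leq-|z|^{1/3}&&\text{if }|\arg z|\geq10\theta_z.\label{neg}
\end{align}

Next we describe the set $\crit(h)$ of critical points of~$h$. For large $a\in\Omega$ put
\[
\delta(a):=1/|\tau'(a)|\quad\text{and}\quad M(a):=|h_0'(a)|+|\tau'(a)e^{\tau(a)}|.
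\]
Then $\exp(-|a|^{1/4})\leq\delta(a)\leq 1$ and $M(a)\geq1/|a|$. We have
$\tau(a+\xi/\tau'(a))=\tau(a)+\xi+o(1)$ as $a\to\infty$, locally uniformly in~$\xi$. So
by~\eqref{hc} every sequence of points $a\to\infty$ in $\Omega$ has a subsequence along which
\begin{equation}\label{limit}
\frac{h'(a+\xi/\tau'(a))}{M(a)}\to A+Be^\xi,\quad\text{where }|A|+|B|=1.
\end{equation}
(The jump of $h_0'$ does not matter, since $A=0$ if $\eta(a)\leq\pi/4$.) The zeros of the limit
are simple and at least $2\pi$ apart. By Hurwitz's theorem we thus have, for large $a\in\Omega$,
\begin{equation}\label{size}
|h'(z)|\asymp M(a)\min\left\{1,\frac{\dist(z,\crit(h))}{\delta(a)}\right\}
\quad\text{for }z\in D(a,3\delta(a)).
\end{equation}
Large critical points $c$ lie in $\Omega$ by~\eqref{hb}. By~\eqref{limit} the disks
$\Delta_c:=D(c,\delta(c))$ have disjoint closures, and by~\eqref{hc} we have
$\re\tau(c)\to-\infty$. Hence \eqref{pos} applies in these disks. For the finitely many
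remaining critical points we choose radii $\delta(c)$ so small that all disks $\Delta_c$ have
disjoint closures. Comparing areas, we see that there are $O(\exp(3r^{1/4}))$ critical points in
$D(0,r)$.

We now move the critical values into the set $Z:=\{\zeta\colon\cos e^\zeta\in\Z\}$.

\begin{lemma}\label{perturb}
There are a transcendental entire function $H$ and a bi-Lipschitz homeomorphism $\phi$ of $\C$
such that
\begin{equation}\label{H}
H(\phi(z))=h(z)+O(1)\quad\text{and}\quad|H'(\phi(z))|\asymp|h'(z)|\quad\text{for }z\in\C,
\end{equation}
$\phi(z)=z+O(|z|^{1/2})$ as $z\to\infty$, and all finite singular values of $H$ lie in
$Z\cap\{\re\zeta>2\}$.
\end{lemma}
\begin{proof}
The cosine is an integer at the points $\pi l\pm i\operatorname{arcosh}k$ with $l\in\Z$ and
$k\in\N$, and every disk of radius $2$ contains such a point. So
$\dist(\zeta,Z)\lesssim e^{-\re\zeta}$ for $\re\zeta\geq 2$. Let $T$ be large. By~\eqref{pos}
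there are numbers $\eps_c$, $c\in\crit(h)$, such that
\[
h(c)+T+\eps_c\in Z\cap\{\re\zeta>2\}\quad\text{and}\quad|\eps_c|\lesssim\exp(-T-|c|^{1/3}),
\]
with a constant independent of~$T$. Let $\chi$ be smooth, with support in $\D$ and $\chi=1$ in
$D(0,1/2)$. Put
\[
\widetilde h(z):=h(z)+T+\sum_c\eps_c\,\chi\!\left(\frac{z-c}{\delta(c)}\right).
\]
The derivatives of the sum vanish outside the annuli $\delta(c)/2\leq|z-c|\leq\delta(c)$. On
such an annulus, $1/h'$ and its first two derivatives with respect to the variable
$\xi=(z-c)/\delta(c)$ are $O(1+|c|)$, by~\eqref{limit}. For large $T$ it follows that
$|\partial\widetilde h-h'|\leq|h'|/2$ in~$\C$. It also follows that the dilatation
\[
\mu=\frac{\dbar\widetilde h}{\partial\widetilde h}
=\frac{\eps_c\,\dbar\chi(\xi)}{\delta(c)h'(z)+\eps_c\,\partial\chi(\xi)},
\]
which we put equal to $0$ outside the annuli, satisfies
\[
\|\mu\|_{W^{2,2}}\lesssim\sum_c\frac{(1+|c|)|\eps_c|}{\delta(c)^2}
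\lesssim e^{-T}\sum_c\exp\!\left(3|c|^{1/4}-|c|^{1/3}\right)\lesssim e^{-T}.
\]
We fix $T$ so large that Lemma~\ref{beltrami} applies. Then $H:=\widetilde h\circ\phi^{-1}$ is
entire, and \eqref{H} holds since $\partial\widetilde h=(H'\circ\phi)\,\partial\phi$.
By~\eqref{hc}, $H$ is transcendental. Its critical values are the numbers $h(c)+T+\eps_c$, and
these have no finite limit point.

It remains to show that $H$ is a covering over every disk free of critical values. If it is not,
then some branch of $H^{-1}$ cannot be continued along some segment in this disk. This gives a
curve $\Gamma$ tending to $\infty$ on which $H$ is bounded and for which
$\int_\Gamma|H'(z)||dz|<\infty$. By~\eqref{pos}, the curve $\phi^{-1}(\Gamma)$ meets only
finitely many of the disks~$\Delta_c$. For large $z$ outside all of these disks we have
$|h'(z)|\gtrsim1/|z|$, by~\eqref{hb} and~\eqref{size}. So the integral diverges, a
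contradiction.
\end{proof}

Put $G_0(\zeta):=\cos e^\zeta$ and $G:=G_0\circ H$. The finite singular values of $G_0$
are~$\pm1$. Hence those of $G$ are integers.

\begin{lemma}\label{verify}
The function $G$ satisfies \eqref{thin} and~\eqref{length}.
\end{lemma}
\begin{proof}
If $\im G_0(\zeta)\geq1$, then $\sinh|e^\zeta|\geq 1$ and thus $\re\zeta\geq-1$. So \eqref{thin}
follows from~\eqref{neg} and Lemma~\ref{perturb}.

Fix $t\in(1,2)$. For $k\in\{\cos,G_0,G\}$, let $\nu_k$ be the measure $|k'|^{1-t}|dz|$ on the
set $\{\im k=1\}$. It is locally finite, since the critical values of $k$ are real.

The set $\{\im\cos u=1\}$, where $u=x+iy$, is given by $\sin x\sinh y=-1$. In each strip
$\pi l<x<\pi(l+1)$ it is the graph of a function with two intervals of monotonicity, and
$|\sin u|\geq|\sinh y|\geq1$ on it. So each of these graphs has bounded mass, and has mass
$O(r)$ in a disk of radius~$r$. Hence $\nu_{\cos}(D(u,r))\lesssim r$ for all $u$ and~$r$. In
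the local coordinate $u=e^\zeta$ we have $d\nu_{G_0}=|u|^{-t}d\nu_{\cos}$. This gives the first
of the estimates
\begin{equation}\label{carl}
\begin{aligned}
\nu_{G_0}(D(\zeta,r))&\lesssim re^{-(t-1)\re\zeta}&&\text{for }r\lesssim1,\\
\nu_{G_0}(D(\zeta,r))&\lesssim r&&\text{for all }r>0.
\end{aligned}
\end{equation}
The second one follows by summation, since $\nu_{G_0}$ is supported in $\{\re\zeta\geq-1\}$.

Suppose now that $|h'|\asymp M$ in a disk $D(a,2\rho)$. By~\eqref{H} and Cauchy's estimate,
$\phi(D(a,\rho))$ is covered by a bounded number of disks on which $H$ is injective, and $H$
maps it into a disk of radius $O(M\rho)$ around $H(\phi(a))$. In the local coordinate
$\zeta=H(z)$ we have $d\nu_G=|H'|^{-t}d\nu_{G_0}$. So \eqref{carl} yields
\begin{equation}\label{local}
\nu_G(\phi(D(a,\rho)))\lesssim
\begin{cases}M^{1-t}\rho&\text{always},\\
M^{1-t}\rho\,e^{-(t-1)\re h(a)}&\text{if }M\rho\lesssim1.\end{cases}
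\end{equation}
We use this to bound $\int(1+|z|)^{-t}d\nu_G$, first over $\phi(\C\setminus\Omega)$ and then
over~$\phi(\Omega)$. Bounded sets can be ignored.

Cover the part of $\C\setminus\Omega$ with $r\leq|z|\leq2r$ by disks $D(a,\rho)$ with centers in
this set and $\rho=\kappa|a||\arg a|$. Here the constant $\kappa$ is so small that
$\eta\geq5\pi/8$ in $D(a,2\rho)$. Since $|\arg a|\gtrsim r^{-1/4}$, this can be done so that the
sum of the radii is $O(r\log r)$. By~\eqref{hb} we may apply~\eqref{local} with
$M=r^{-1/2+o(1)}$. The contribution to the integral is thus at most
\[
r^{-t}\,r^{(t-1)/2+o(1)}\,r\log r=r^{-(t-1)/2+o(1)},
\]
which is summable over $r=2^j$.

Outside a bounded set, $\tau$ is injective on $\{\eta<\pi\}$. So, apart from a bounded set,
$\Omega$ is covered by disks $D(a,\delta(a))$ with $a\in\Omega$ for which the points $\tau(a)$
are at least $1/2$ apart. By~\eqref{size}, the set $D(a,\delta(a))\setminus\crit(h)$ is in turn
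covered by disks of radius comparable to $2^{-l}\delta(a)$, boundedly many for each $l\geq0$,
such that $|h'|\asymp2^{-l}M(a)$ in the disks of twice the radius. Since
$\sum_l2^{-l(2-t)}<\infty$, the estimate~\eqref{local} remains valid with $\rho=\delta(a)$ and
$M=M(a)$.

If $\re\tau(a)\geq0$, we use $M(a)\geq e^{\re\tau(a)}/\delta(a)$ and
$\delta(a)/|a|\leq1/|\tau(a)|$. The contribution of $\phi(D(a,\delta(a)))$ is then
$O(|\tau(a)|^{-t}e^{-(t-1)\re\tau(a)})$. This is summable, because $t>1$ and the points
$\tau(a)$ are separated.

If $\re\tau(a)<0$, then $M(a)\delta(a)\lesssim1$ and $|a|^{-t}M(a)^{1-t}\delta(a)\leq 1$.
By~\eqref{pos} the contribution is $O(\exp(-(t-1)|a|^{1/3}))$. This is summable as well, because
$D(0,r)$ contains only $O(\exp(2r^{1/4}))$ of the points~$a$.
\end{proof}

\begin{lemma}\label{escape}
The function $g:=\exp(-2\pi iG)$ satisfies $\dim I(g)\geq s$.
\end{lemma}
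\begin{proof}
By~\eqref{nec} we may assume that $s>1$. Then $\theta(x)=x^{-\gamma}$ and
$s=(2+\gamma)/(1+\gamma)$. We consider closed disks of three types:
\begin{itemize}
\item[(A)] radius $\kappa|a|\theta_a$ and center $a$, where $|a|$ is large and
$\arg a=\theta_a$;
\item[(B)] radius $1/2$ and center $b\in\pi i/2+\Z+2\pi i\Z$, where $\re b$ is large;
\item[(C)] radius $1/2$ and center $c\in-\pi/2+2\pi\Z+i\Z$, where $\im c$ is large.
\end{itemize}
Here $\kappa>0$ is a small constant. For $a$ as in (A), the points $z$ of
$\phi^{-1}(D(a,|a|\theta_a/2))$ satisfy $\theta_z/4\leq\arg z\leq3\theta_z$. So by \eqref{hb},
\eqref{pos} and~\eqref{H} we have $|H'|\asymp|h_0'(a)|$ and $\re H\geq|a|^{1/3}/2$ in
$D(a,|a|\theta_a/2)$.

We use the maps $H$ and $\log$ on disks of type (A), the map $\exp$ on disks of type (B), and
the map $-2\pi i\cos$ on disks of type~(C). In each case the quotient of the derivative and its
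value at the center lies in $D(1,3/4)$, provided $\kappa$ is small. After rescaling, these maps
are therefore uniformly bi-Lipschitz.

The image of a disk of type (A) under $H$ contains a disk of radius comparable to
$X:=|h_0(a)|\theta_a$, and hence contains $N\asymp X^2$ disks of type~(B). The image of a disk
of type (B) contains $D(iX,X/4)$, where now $X:=e^{\re b}$, and this contains $N\asymp X^2$
disks of type~(C). In both cases the preimages of these $N$ disks have size comparable to
$\rho:=1/X$, relative to the original disk. A set of relative diameter $r\in[\rho,1]$ meets
$O(Nr^2)$ of them.

The image of a disk of type (C) contains $D(X,X/4)$, where $X:=2\pi\sinh(\im c)$. The points
\[
x+i(\theta(x)+2\pi l),\quad x\in\theta(X)\Z,\quad l\in\Z,\quad
|x-X|\leq\frac X{10},\quad|2\pi l|\leq\frac X{10},
\]
are logarithms of centers of disks of type~(A). Their number is $N\asymp X^{2+\gamma}$. We pull
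these disks back by the corresponding branches of the logarithm and then by $-2\pi i\cos$. The
resulting sets have relative size comparable to $\rho:=X^{-1-\gamma}$, and $N\asymp\rho^{-s}$.
A set of relative diameter $r$ meets $O(r/\rho)$ of them if $\rho\leq r\leq1/X$, and $O(Nr^2)$
of them if $1/X\leq r\leq1$.

All these counts are $O(Nr^s)$. Starting with one disk of type (A), repeating the three steps
and identifying each disk affinely with $\overline\D$, we obtain a tree as in Lemma~\ref{tree}.
The numbers $X$, and the moduli of the centers, tend to $\infty$ with the depth. So the limit
set is contained in $I(g)$ and has dimension at least~$s$.
\end{proof}

We can now complete the proof of Theorem~\ref{thm1}. The values $\log(\pi/2)$ and $\log\pi$ are
not singular values of $H$ and are thus taken infinitely often. The preimages of the first are
simple zeros of $g-1$, and those of the second are multiple zeros. Since the finite singular
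values of $G$ are integers, it follows that $\sing(g^{-1})=\{0,1,\infty\}$. Let $z_0$ be a simple
zero of $g-1$ and put
\[
f(z):=\frac{g(z+z_0)-1}{g'(z_0)}.
\]
Then $f$ is an entire function in $\S_3$, with finite singular values $0$ and $v:=-1/g'(z_0)$.
It has infinitely many simple zeros and satisfies $f(0)=0$ and $f'(0)=1$.

Let $s\leq d<2$ with $d>1$. The conditions \eqref{thin} and~\eqref{length} also hold for
$G(z+z_0)$. So Lemma~\ref{upper} gives $\dim J(f_\lambda)\leq d$ for small~$\lambda$. By
Theorem~\ref{thm3} we have $\dim J(f_\lambda)>d$ for some $\lambda$ with $0<|\lambda|<1$.
Lemma~\ref{cont} now yields a parameter with $\dim J(f_\lambda)=d$. For $d=2$ we choose
$\lambda$ such that $|\lambda|>1$ and $f(\lambda v)=0$. Then $f_\lambda$ maps both finite
singular values to the repelling fixed point $0$, and $J(f_\lambda)=\CC$ as in the proof of
Theorem~\ref{thm2}.

Rempe and Stallard~\cite{RS} proved that the dimension of the escaping set of an entire function
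in $\B$ is unchanged by pre- and postcomposition with non-constant affine maps. Hence
$\dim I(f_\lambda)=\dim I(g)$ for all $\lambda\neq0$. This number is at least $s$ by
Lemma~\ref{escape}. By~\eqref{nec} and Lemma~\ref{upper} it is at most
$\inf_\lambda\dim J(f_\lambda)\leq s$. Thus $\dim I(f_\lambda)=s$ for all $\lambda\neq 0$. \qed

\begin{remark}
For $d<2$ the functions obtained in Theorems~\ref{thm1} and~\ref{thm2} are hyperbolic: all
finite singular values are attracted by the fixed point~$0$. For fixed $s<2$, all admissible
values of $d$ occur in a single family $\lambda f$.
\end{remark}

\begin{remark}
For $1<s<2$, the functions of Fu and Su~\cite{FuSu} have essentially the slowest growth that is
compatible with $\dim I(f)=s$. Our functions grow much faster, so Theorem~\ref{thm1} does not
contain that part of their work.
\end{remark}

\end{document}
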